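\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Bi}{\square^{-1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\title{Non-Uniqueness of Finite Energy Solutions for the Supercritical Defocusing Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that finite energy solutions of $\square u+|u|^{p-1}u=0$ in three space dimensions are not unique, for every $p>5$. One compactly supported datum, of arbitrarily small energy, has a continuum of global solutions, and all of them conserve the energy. For every $p>3$, uniqueness fails in $C_tH^s_x$ for all $s$ below the scaling exponent. Thus the regularity required by the Strichartz estimates is necessary for uniqueness itself.
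\end{abstract}

\section{Introduction}

A main use of Strichartz estimates is to solve semilinear wave equations, uniquely, for rough data. The model is the real-valued defocusing equation
\begin{equation}\label{nlw}
\square u+F(u)=0,\qquad F(u)=|u|^{p-1}u,\qquad (u,\partial_tu)|_{t=0}=(f,g)
\end{equation}
on $[0,\infty)\times\R^n$, where $\square=\partial_t^2-\Delta$. The limits of the linear estimates are now understood; for the delicate $L^q_tL^\infty_x$ cases see Fang and Wang \cite{FW} and Guo, Li, Nakanishi and Yan \cite{GLNY}. By scaling, none of these estimates can control \eqref{nlw} below a critical regularity. For large $p$ the energy space lies below that regularity. Solutions of finite energy still exist there, and their uniqueness is an old problem, going back to Segal \cite{Se} and Lions \cite{Li}. In this paper we settle it in three dimensions.

We write $\D=\sqrt{-\Delta}$, $u[t]=(u(t),\partial_tu(t))$, $\Hs^s=H^s\times H^{s-1}$ and $\la y\ra=1+|y|$. A hat denotes the Fourier transform in $x$. We set
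$$a=\frac{2}{p-1},\qquad s_c=\frac n2-a,\qquad \rho=t+|x|.$$
The energy space is $\E=(H^1\cap L^{p+1})\times L^2$, and the energy is
$$E(f,g)=\int\Big(\frac12|\nabla f|^2+\frac12 g^2+\frac{|f|^{p+1}}{p+1}\Big)\dd x.$$
For $n=3$, we have $s_c>1$ exactly when $p>5$.

\begin{defi}
A finite energy solution of \eqref{nlw} is a distributional solution such that $t\mapsto u[t]$ is weakly continuous from $[0,\infty)$ to $\E$, $u[0]=(f,g)$, and $E(u[t])\le E(f,g)$ for all $t$.
\end{defi}

The classical theory can be summarized as follows. Only part (I) is used below.

\begin{thm}[Classical Theory]\label{cls}
{\rm (I)} For $n\ge3$ and $p>1$, every datum in $\E$ has a finite energy solution \cite{Se,Li,Sa}.

{\rm (II)} This solution is unique if $p<\frac{n+2}{n-2}$ \cite{GV}.

{\rm (III)} For $n=3$ and $p\ge3$, every datum in $\dot H^{s_c}\times\dot H^{s_c-1}$ has a unique local solution which is continuous in that space and belongs to $L^{2(p-1)}_{t,x}$ \cite{LS}.
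\end{thm}

For the energy critical power see \cite{SS}. Above it, the closest results known to us are these.
\begin{itemize}
\item Struwe \cite{St} proved that a smooth solution, while it exists, is unique among finite energy solutions.
\item Lebeau \cite{Le} and Christ, Colliander and Tao \cite{CCT} proved loss of regularity and norm inflation. Ibrahim, Majdoub and Masmoudi \cite{IMM} proved that the flow is not uniformly continuous in the energy space. None of these results produces two solutions with the same datum.
\item Shao, Wei and Zhang \cite{SWZ} constructed blow-up solutions for $n\ge4$ and large powers.
\end{itemize}

So one is left with the question: {\sf Does the datum still determine the solution when $s<s_c$? In particular, is a finite energy solution unique when $p>5$, at least if it conserves the energy?}

The answer is no.

\begin{thm}\label{energy}
Let $n=3$ and $p>5$. There are a datum $(f,g)\in\E$, compactly supported and smooth outside the origin, and global solutions $u_\theta$, $-1\le\theta\le1$, of \eqref{nlw}, such that
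$$u_\theta[\cdot]\in C([0,\infty);\E),\qquad E(u_\theta[t])=E(f,g)\quad(t\ge0).$$
The $u_\theta$ are pairwise distinct on every interval $[0,T]$, and each of them is a limit in $C([0,T];\E)$ of classical solutions with $C_c^\infty$ data. The norm and the support of the datum can be taken arbitrarily small.
\end{thm}

This comes from a result which covers every superconformal power.

\begin{thm}\label{gen}
Let $n=3$ and $p>3$. There are a compactly supported datum with
\begin{equation}\label{data}
|\partial^\alpha f|+|x|\,|\partial^\alpha g|\le C_\alpha|x|^{-a-|\alpha|}\qquad\text{for all }\alpha,
\end{equation}
and global solutions $u_\theta$, $-1\le\theta\le1$, of \eqref{nlw}, pairwise distinct on every $[0,T]$, with the following properties.

{\rm (I)} $u_\theta$ is continuous except at $(t,x)=(0,0)$, and $|u_\theta|\le C\rho^{-a}$.

{\rm (II)} $u_\theta[\cdot]\in C([0,\infty);\Hs^s)$ for every $s<s_c$.

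{\rm (III)} For every $T$, $u_\theta$ is a limit in $C([0,T];L^2)$ of classical solutions whose data are in $C_c^\infty$ and converge to $(f,g)$ in every $\Hs^s$, $s<s_c$.
\end{thm}

\begin{rem}
By (I) and compact support, $u_\theta\in L^q([0,T];L^r_x)$ whenever $\frac32-\frac3r-\frac1q<s_c$. So $u_\theta$ has every Strichartz norm that the regularity of its datum predicts, including the $L^q_tL^\infty_x$ norms of \cite{FW}. It even lies in the weak space $L^{2(p-1),\infty}_{t,x}$, which should be compared with Theorem \ref{cls}(III).
\end{rem}

\begin{rem}
By (III), approximation by smooth data does not select a solution. The classical flow has no continuous extension to $\Hs^s$, $s<s_c$, or to $\E$ when $p>5$, even as a map into distributions.
\end{rem}

The phenomenon occurs near every datum, and it persists in higher dimensions.

\begin{thm}\label{dense}
Let $p>5$. For $n=3$, the data with a continuum of finite energy solutions are dense in $\E$. For every $n\ge4$, there is a compactly supported datum in $\E$ with a continuum of finite energy solutions.
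\end{thm}

\begin{rem}
We do not treat $n\ge4$ with $\frac{n+2}{n-2}<p\le5$, because the proof uses the positivity of the fundamental solution. We also make no claim about radial data, or about blow-up from smooth data.
\end{rem}

The proof has two parts. In Section 3 we choose a discretely self-similar function $U$ which solves \eqref{nlw} with an external force, and at which the linearized equation is unstable. The idea of deriving non-uniqueness from a self-similar instability is due to Jia and \v Sver\'ak \cite{JS}. It was carried out for fluids, with a force, by Vishik \cite{Vi} and by Albritton, Bru\'e and Colombo \cite{ABC}. Here the potential $F'(U)$ is nonnegative, and the instability comes from parametric resonance.

In Section 4 we remove the force. A free spherical pulse $h$ of width $\delta$ and height $\delta^{-1/p}$ has a negligible potential $F'(h)$, while $F(h)$ has a nonzero limit on a light cone. We show that such limits span a dense set of forces, so the force can be replaced by free waves coming from the datum. The creation of a mean field by rapid oscillations is known in nonlinear optics as rectification \cite{JMR}, and it also underlies convex integration. For other non-uniqueness constructions, see \cite{QZ} on weak solutions of a semilinear wave equation, and \cite{CP} on the Navier--Stokes equations with critical multiscale data.

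\section{Pointwise Estimates}

In Sections 2--5 we take $n=3$ and $p>3$. Then $0<a<1$ and $ap=a+2$. Let $\mathbb H=[0,\infty)\times\R^3$, and let
$$\Bi G(t,x)=\frac1{4\pi}\int_{|x-x'|\le t}\frac{G(t-|x-x'|,x')}{|x-x'|}\dd x'$$
be the solution of $\square u=G$ with zero data. This operator preserves positivity, and
\begin{equation}\label{volt}
\|\Bi G(t)\|_{L^\infty}\le\int_0^t(t-t')\|G(t')\|_{L^\infty}\dd t'.
\end{equation}
The same bound holds within any backward light cone. With Gronwall's inequality, it gives uniqueness, stability and finite speed of propagation for bounded solutions. The next estimates are in the style of John \cite{Jo}.

\begin{lem}\label{point}
{\rm (I)} If $0\le\gamma<1$, then $\Bi(\rho^{-\gamma-2})\lesssim\rho^{-\gamma}$.

{\rm (II)} Fix $x_0\in\R^3$, $m>2$ and a compact interval $I\subset(-\infty,0)$, and put $r=|x-x_0|$. For continuous $\Gamma$ supported in $I$,
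$$\big|\Bi\big(\Gamma(t-r)r^{-m}\big)\big|\lesssim\|\Gamma\|_*\la\rho\ra^{-1},\qquad \|\Gamma\|_*:=\sup_\sigma\Big|\int_{-\infty}^\sigma\Gamma\Big|.$$

{\rm (III)} If $G\ge0$, then
$$\Bi\big(t^{-2}\Bi G\big)(t,x)\le\frac1{4\pi t}\int_0^t\|G(t')\|_{L^1}\frac{\mathrm dt'}{t'}.$$
\end{lem}

\begin{proof}
If $G$ is radial about $x_0$, then
$$\Bi G=\frac1{4r}\int_{|t-r|}^{t+r}\int_{-\eta}^{t-r}r'G(t',r')\dd\sigma\dd\eta,\qquad t'=\frac{\eta+\sigma}2,\quad r'=\frac{\eta-\sigma}2.$$
For (I) take $x_0=0$; the inner integral is $O(\eta^{-\gamma})$. For (II), the function $\sigma\mapsto 1_{[-\eta,t-r]}(\sigma)(r')^{1-m}$ has supremum and total variation $O(\la\eta\ra^{1-m})$ on $I$. Integrating by parts, the inner integral is $O(\|\Gamma\|_*\la\eta\ra^{1-m})$. Both bounds follow by integrating in $\eta$, separately for $r\le t/2$ and $r\ge t/2$.

For (III), note that $\D^{-2}\sin(\sigma\D)\sin(\sigma'\D)$ has kernel $(8\pi|x|)^{-1}$ on $|\sigma-\sigma'|<|x|<\sigma+\sigma'$, and zero elsewhere. So the operator in (III) has the kernel
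$$\frac1{8\pi|x|}\int_{t_-}^{t_+}\frac{\mathrm d\tau}{\tau^2}=\frac1{8\pi t_-t_+},\qquad t_\pm=\frac{t+t'\pm|x|}2,$$
supported in $|x|<t-t'$. There $t_-\ge t'$ and $t_+\ge t/2$.
\end{proof}

Let $Z$ and $Y$ be the Banach spaces of real continuous functions on $\mathbb H\setminus\{0\}$ with norms
$$\|z\|_Z=\sup\rho^a|z|,\qquad \|G\|_Y=\sup\rho^{a+2}|G|.$$
Then $F$ maps $Z$ to $Y$, and $\Bi$ is bounded from $Y$ to $Z$ by Lemma \ref{point}(I). To see that $\Bi G$ is continuous, take $a<\gamma<1$ and note that the part of $G$ in $\rho<\delta$ contributes $O(\delta^{\gamma-a}\rho^{-\gamma})$.

The dilations
$$Sz(t,x)=2^az(2t,2x),\qquad S_1G(t,x)=2^{a+2}G(2t,2x)$$
are isometries of $Z$ and $Y$ respectively. They satisfy $F(Sz)=S_1F(z)$ and $\Bi S_1=S\Bi$. Sums over scales will be controlled by
\begin{equation}\label{sum}
\sum_{k\in\mathbb Z}(2^k\rho)^{\lambda}\la2^k\rho\ra^{-\lambda'}\lesssim1,\qquad 0<\lambda<\lambda'.
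\end{equation}
These sums converge locally uniformly off the origin, and $\Bi$ may be applied term by term by dominated convergence.

\section{An Unstable Background}

In this section we construct $U$ and study the equation linearized at $U$. Fix $\gamma\in(a,1)$ and put $\beta=4-\gamma>3$. Choose $\omega\in\frac{2\pi}{\log2}\mathbb N$ so large that $\epsilon:=(\beta-\frac12)/\omega\le\frac18$. With $\vartheta=\omega\log t$, set
$$y(t)=t^\beta\e^{\frac\epsilon2\sin2\vartheta}\cos\vartheta,\qquad
V(t)=\frac{\frac14+\omega^2(1+4\epsilon\sin2\vartheta-4\epsilon^2\cos^4\vartheta)}{t^2}.$$
As in the classical example of von Neumann and Wigner, the solution is chosen first and the potential is read off. Writing $y=t^{1/2}\e^{Q(\vartheta)}\cos\vartheta$ with $Q'=2\epsilon\cos^2\vartheta$, one checks that
$$y''+Vy=0,\qquad 0<V\lesssim t^{-2},\qquad V(2t)=\tfrac14V(t),\qquad y(2t)=2^\beta y(t).$$
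The map $v\mapsto v(2\,\cdot)$ acts on the solutions of $v''+Vv=0$ and doubles Wronskians. Hence there is a second solution $\tilde y$ with $\tilde y(2t)=2^{1-\beta}\tilde y(t)$.

Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$. Define
$$U=\Big(\frac{V(t)}p\Big)^{\frac1{p-1}}\chi\Big(\frac{|x|}t\Big)\chi(t),\qquad W=F'(U),\qquad W_0=V(t)\,\chi\Big(\frac{|x|}t\Big)^{p-1}.$$
Then $U\in Z$, $0\le W\le W_0\lesssim\rho^{-2}$, and $W=W_0$ for $t\le2$. The aim of this section is the following.

\begin{prop}\label{lin}
The operator $Lz=z+\Bi(Wz)$ on $Z$ has a bounded linear right inverse $R$, and there is a nonzero $\Phi\in Z$ with $L\Phi=0$.
\end{prop}

We begin with the equation $\square v+V(t)v=0$ on the Fourier side. Put $\ell(t)=\min(t,|\xi|^{-1})$. If $v''+(|\xi|^2+V)v=q$ and $N=|v|+\ell|v'|$, then, uniformly in $\xi$ and $0<t_0\le t$,
\begin{equation}\label{ode}
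N(t)\lesssim\ell(t)^\beta\Big(\ell(t_0)^{-\beta}N(t_0)+\int_{t_0}^t\ell^{1-\beta}|q|\dd t'\Big).
\end{equation}
By Duhamel's formula it suffices to check this for $q=0$. For $\xi=0$, expand $v$ in $y$ and $\tilde y$. On $t\le|\xi|^{-1}$, treat $|\xi|^2v$ as a perturbation and use Gronwall's inequality with $\int_0^{1/|\xi|}|\xi|^2t\dd t\le1$. On $t\ge|\xi|^{-1}$, treat $Vv$ as a perturbation and use $\int_{1/|\xi|}^\infty|\xi|^{-1}V\dd t\lesssim1$.

\begin{lem}\label{mode}
There is a continuous function $\phi$, supported in $|x|\le t$, such that
$$\phi+\Bi(W_0\phi)=0,\qquad \int\phi(t,x)\dd x=y(t),\qquad |\hat\phi|+\ell|\partial_t\hat\phi|\lesssim\ell^\beta.$$
In particular $|\phi|\lesssim t^{\beta-3}$.
\end{lem}

\begin{proof}
Take $\chi_0\in C_c^\infty(|x|<1)$ with integral $1$. Let $\phi_\delta$ solve $\square\phi_\delta+V\phi_\delta=0$ for $t\ge\delta$, with
$$\phi_\delta[\delta]=(y(\delta),y'(\delta))\,\delta^{-3}\chi_0(x/\delta).$$
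It is supported in $|x|\le t$ and has integral $y(t)$. By \eqref{ode} it satisfies the stated Fourier bounds, uniformly in $\delta$. Since $\beta>3$, we have $\ell^\beta\in L^1_\xi$, so the $\phi_\delta$ are bounded and equicontinuous on compact subsets of $t>0$. Let $\phi$ be a subsequential limit. It solves the same equation with the same bounds. Since $\hat\phi$ and $\partial_t\hat\phi$ tend to $0$ as $t\to0$, Duhamel's formula gives $\phi=-\Bi(V\phi)$. Finally $V=W_0$ on the support of $\phi$.
\end{proof}

Subtracting a suitable multiple of $\phi$ makes a forward solution decay.

\begin{lem}\label{decay}
Let $G$ be continuous and supported in $\{1\le t\le4,\ |x|\le3t\}$. There is a continuous $w$, depending linearly on $G$ and supported in $|x|\le3t$, such that
$$w+\Bi(W_0w)=\Bi G,\qquad |w|\lesssim\la t\ra^{-\gamma}\|G\|_{L^\infty}.$$
\end{lem}

\begin{proof}
Let $\|G\|_{L^\infty}=1$. By \eqref{volt}, the equation has a solution $z$ vanishing for $t\le1$. It is $O(1)$ for $t\le8$, and is supported in $|x|\le\min(3t,t+8)$. For $t\ge8$ this support lies in $|x|\le2t$, where $W_0=V$. Therefore
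$$\int z\dd x=c\,y(t)+\tilde c\,\tilde y(t),\qquad t\ge8.$$
The energy inequality bounds $z[8]$ in $\Hs^1$, so $c,\tilde c=O(1)$. Put $w=z-c\phi$. It solves the required equation and is $O(1)$ for $t\le8$.

For $t\ge8$ we have $\hat w(t,0)=\tilde c\tilde y(t)=O(t^{1-\beta})$. If $|\xi|\le\frac18$, apply \eqref{ode} to $v=\hat w(t,\xi)-\hat w(t,0)$, with $t_0=8$ and $q=-|\xi|^2\hat w(t,0)$. Since $w[8]$ is bounded in $L^2\times L^2$ and has bounded support, $N(8)\lesssim|\xi|$. Thus
$$|\hat w(t,\xi)|\lesssim|\xi|\ell^\beta+1\lesssim\ell^{\beta-1}.$$
The part of $\hat w$ in $|\xi|\ge\frac18$ stays bounded in $L^2$, again by \eqref{ode}. Hence $\|w(t)\|_{L^2}\lesssim t^{\beta-5/2}$ for $t\ge8$. By the support property,
$$\|w(t)\|_{L^1}\lesssim t^{\beta-1}=t^{3-\gamma}\qquad\text{for all }t>0.$$
Now iterate the equation once:
$$w=\Bi G-\Bi(W_0\Bi G)+\Bi\big(W_0\Bi(W_0w)\big).$$
The first two terms are $O(\rho^{-\gamma})$ by Lemma \ref{point}(I). By Lemma \ref{point}(III), the last one is bounded by $Ct^{-1}\int_0^t(t')^{-\gamma}\dd t'\lesssim t^{-\gamma}$.
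\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
Let $v\in Z$. Choose $\eta\in C_c^\infty(1,4)$ with $\sum_{k\in\mathbb Z}\eta(2^kt)=1$, and let $w_k$ be given by Lemma \ref{decay} for $G_k=-\eta(t)W_0S^{-k}v$. Then $|G_k|\lesssim\|v\|_Z$. Since $W_0(2\,\cdot)=W_0/4$, we have $\sum_kS_1^kG_k=-W_0v$. Since $0<a<\gamma$, \eqref{sum} shows that $z_0=v+\sum_kS^kw_k$ satisfies
$$\|z_0\|_Z\lesssim\|v\|_Z,\qquad z_0+\Bi(W_0z_0)=v.$$
To pass from $W_0$ to $W$, use \eqref{volt} to solve
$$z_1+\Bi(Wz_1)=\Bi\big((W_0-W)z_0\big),\qquad z_1=0\ \text{ for }t\le2.$$
Then $|z_1|\lesssim\|v\|_Z$ for $t\le3$. As $W=0$ for $t\ge3$, the function $z=z_0+z_1$ satisfies $\|Wz\|_Y\lesssim\|v\|_Z$. It also satisfies $z=v-\Bi(Wz)$, so $\|z\|_Z\lesssim\|v\|_Z$. We set $Rv=z$.

The same correction, applied with $v=0$ and $z_0=\phi$, gives $\Phi\in Z$ with $L\Phi=0$ and $\Phi=\phi$ for $t\le2$.
\end{proof}

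\section{Spherical Pulses}

We now show that free waves can imitate an arbitrary discretely self-similar force.

\begin{defi}
A multiscale wave is a sum $h=\sum_{k\ge0}S^kh_k$, where the $h_k$ range over a finite set of real solutions of $\square h_k=0$ on $\mathbb H$ with $C_c^\infty$ data.
\end{defi}

Multiscale waves form a vector space which $S$ maps into itself. They belong to $Z$, by $|h_k|\lesssim\la\rho\ra^{-1}$ and \eqref{sum}. Their data are compactly supported and satisfy \eqref{data}.

We measure them in a norm weaker than that of $Z$. For $P\in\mathbb H\setminus\{0\}$ define a positive measure $\mu_P$ by
$$\int\psi\dd\mu_P=\rho(P)^a\,\Bi(\rho^{-a-2}\psi)(P).$$
Its mass is bounded uniformly in $P$, by Lemma \ref{point}(I). Put
$$\kappa(h)=\sup_P\|\rho^ah\|_{L^{p-1}(\mu_P)}.$$
Then $\kappa$ obeys the triangle inequality, $\kappa(Sh)=\kappa(h)$ and $\kappa(h)\lesssim\|h\|_Z$. Since $|F(v+h)-F(v)-F(h)|\lesssim|v|^{p-1}|h|+|v||h|^{p-1}$, H\"older's inequality for $\mu_P$ gives
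\begin{equation}\label{cross}
\big\|\Bi\big(F(v+h)-F(v)-F(h)\big)\big\|_Z\lesssim\|v\|_Z^{p-1}\kappa(h)+\|v\|_Z\,\kappa(h)^{p-1}.
\end{equation}

Let $\mathcal C$ be the space of real continuous $G$ on $\mathbb H$ with $G(0)=0$ and $\la\rho\ra^3G\to0$ at infinity, normed by $\sup\la\rho\ra^3|G|$. As $a+2<3$, \eqref{sum} shows that
$$\Sigma G=\sum_{k\ge0}S_1^kG$$
defines a bounded operator from $\mathcal C$ to $Y$.

\begin{prop}\label{force}
For every $G\in\mathcal C$ and $\varepsilon>0$ there is a multiscale wave $h$ with
$$\kappa(h)+\|\Bi(F(h)-\Sigma G)\|_Z<\varepsilon.$$
\end{prop}

To prove this, define for $G\in Y$
$$d(G)=\sup_{\varepsilon>0}\ \inf\big\{\|\Bi(F(h)-G)\|_Z:\ h\text{ multiscale},\ \kappa(h)\le\varepsilon\big\}.$$
We must show that $d\circ\Sigma=0$. Although $F$ is nonlinear, this is a linear problem.

\begin{lem}\label{semi}
The function $d$ is a continuous seminorm on $Y$, and $d(S_1G)\le d(G)$.
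\end{lem}

\begin{proof}
Taking $h=0$ gives $d(G)\lesssim\|G\|_Y$. Homogeneity follows from $F(ch)=F(c)F(h)$, and the last claim by replacing $h$ with $Sh$.

Given $G_1,G_2$ and $\varepsilon$, first choose a multiscale wave $h'$ with $\kappa(h')\le\varepsilon$ and error at most $d(G_1)+\varepsilon$ for $G_1$. Then choose $h''$ with error at most $d(G_2)+\varepsilon$ for $G_2$, and with $\kappa(h'')\le\varepsilon$ so small, in terms of $\|h'\|_Z$, that the left side of \eqref{cross} for $(v,h)=(h',h'')$ is at most $\varepsilon$. Now $\kappa(h'+h'')\le2\varepsilon$, and the error of $h'+h''$ for $G_1+G_2$ is at most $d(G_1)+d(G_2)+3\varepsilon$.
\end{proof}

By a \emph{spherical source} we mean a function
\begin{equation}\label{sph}
G(t,x)=\psi(t-|x-x_0|)\,|x-x_0|^{-p},
\end{equation}
where $x_0\in\R^3$, and $\psi$ is continuous and supported in a compact interval $I\subset(-\infty,0)\setminus\{-|x_0|\}$. With $r=|x-x_0|$, the shell $\{t-r\in I\}\subset\mathbb H$ avoids both the line $r=0$ and the origin. On it we have $r\sim\rho\ge c_0$ for some $c_0>0$. Since $p>3$, spherical sources belong to $\mathcal C$.

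\begin{lem}\label{pulse}
If $G$ is a spherical source, then $d(\Sigma G)=0$.
\end{lem}

\begin{proof}
Divide $I$ into intervals $J$ of length at most $\delta_1$, with midpoints $\sigma_J$. Fix $0\le\chi_1\in C_c^\infty(\R)$ with $\int\chi_1^p=1$. For small $\delta_2$ put
$$\zeta(\sigma)=\sum_Jc_J\,\delta_2^{-1/p}\chi_1\Big(\frac{\sigma-\sigma_J}{\delta_2}\Big),\qquad F(c_J)=\int_J\psi.$$
Then $\zeta\in C_c^\infty(I)$ and $\int_JF(\zeta)=\int_J\psi$, so
\begin{equation}\label{spike}
\|\zeta\|_{L^p}^p\le\|\psi\|_{L^1},\qquad \|F(\zeta)-\psi\|_*\le2\delta_1\|\psi\|_{L^\infty},\qquad \lim_{\delta_2\to0}\|\zeta\|_{L^{p-1}}=0.
\end{equation}
The function $h_0=\zeta(t-r)/r$ is a smooth free wave on $\mathbb H$ with compactly supported data. For an integer $K\ge1$ let
$$h=\sum_{j\ge0}S^{Kj}h_0,\qquad G_K=\sum_{j\ge0}S_1^{Kj}G.$$
The constants below may depend on $G$, but not on $K,\delta_1,\delta_2$.

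Let $\zeta_k(P)$ be the value of $|\zeta(t-r)|$ at the point $2^kP$, and let $\zeta^*=\sup_{k\ge0}\zeta_k$. By scaling and Lemma \ref{point}(II) with $m=a+2$,
$$\int\zeta_k^q\dd\mu_P\lesssim\|\zeta\|_{L^q}^q\,(2^k\rho(P))^a\la2^k\rho(P)\ra^{-1},\qquad q=p-1,\ p.$$
Summing by \eqref{sum}, we get
\begin{equation}\label{star}
\sup_P\|\zeta^*\|_{L^q(\mu_P)}\lesssim\|\zeta\|_{L^q},\qquad q=p-1,\ p.
\end{equation}
Moreover
$$\rho^a|S^kh_0|\lesssim(2^k\rho)^{a-1}\,1_{\{2^k\rho\ge c_0\}}\,\zeta^*.$$
Hence $\rho^a|h|\lesssim\zeta^*$, and $\kappa(h)\lesssim\|\zeta\|_{L^{p-1}}$.

At a given point, consider the first $j\ge0$ with $2^{Kj}\rho\ge c_0$. The earlier terms of $h$ vanish, and the later ones have total size $O(2^{-K(1-a)}\zeta^*\rho^{-a})$. Therefore
$$\Big|F(h)-\sum_jF(S^{Kj}h_0)\Big|\lesssim2^{-K(1-a)}(\zeta^*)^p\rho^{-a-2}.$$
On the other hand, Lemma \ref{point}(II) with $m=p$, together with \eqref{sum}, gives
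$$\Big\|\sum_jS^{Kj}\Bi(F(h_0)-G)\Big\|_Z\lesssim\|F(\zeta)-\psi\|_*.$$
By \eqref{spike} and \eqref{star},
$$\|\Bi(F(h)-G_K)\|_Z\lesssim2^{-K(1-a)}+\delta_1.$$
Letting $\delta_2\to0$ and then $\delta_1\to0$, we obtain $d(G_K)\lesssim2^{-K(1-a)}$. Finally $\Sigma G=\sum_{k=0}^{K-1}S_1^kG_K$. So Lemma \ref{semi} gives $d(\Sigma G)\lesssim K2^{-K(1-a)}$, and we let $K\to\infty$.
\end{proof}

\begin{lem}\label{span}
The spherical sources span a dense subspace of $\mathcal C$.
\end{lem}

\begin{proof}
A functional on $\mathcal C$ is a measure $\nu$ on $\mathbb H$ with $\nu(\{0\})=0$ and $\int\la\rho\ra^{-3}\dd|\nu|<\infty$. Suppose that $\nu$ annihilates all spherical sources. By the Hahn--Banach theorem, it suffices to show that $\nu=0$.

For $(t,x)\ne0$, the set of $x_0$ with $t-|x-x_0|=-|x_0|$ has measure zero. By Fubini's theorem, the cone defined by this equation is $|\nu|$-null for almost every $x_0$. For such $x_0$, dominated convergence shows that $\nu$ annihilates \eqref{sph} for every $\psi\in C_c(-\infty,0)$.

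Let $\hat\varphi\in C_c^\infty(\R^3\setminus\{0\})$, and integrate in $x_0$ against $\D\varphi(x_0)$. The double integral converges absolutely, because $|x_0|\ge|t-|x||-C$ on the support of \eqref{sph}. By Kirchhoff's formula,
$$\int\D\varphi(x_0)\frac{\psi(t-|x-x_0|)}{|x-x_0|^p}\dd x_0=4\pi\int\psi(-\tau)(t+\tau)^{1-p}\sin((t+\tau)\D)\varphi(x)\dd\tau.$$
Since $\psi$ is arbitrary, the two functions
$$A_\pm(\tau)=\int(t+\tau)^{1-p}\,\e^{\pm i(t+\tau)\D}\varphi(x)\dd\nu(t,x)$$
agree for real $\tau\ge1$.

Recall the stationary phase bound $|\e^{\pm i\sigma\D}\varphi(x)|\le C_M\sigma^{-1}\la\sigma-|x|\ra^{-M}$ for $\sigma\ge1$. Here $C_M$ is controlled by finitely many derivatives of $\hat\varphi$, once its support is fixed. Apply this with $\sigma=t+\operatorname{Re}\tau$ to the function $\e^{\mp(\operatorname{Im}\tau)\D}\varphi$. For $\operatorname{Re}\tau\ge1$ and bounded $\operatorname{Im}\tau$, the integrands are then $O(\la\rho\ra^{-p})$. So the $A_\pm$ are holomorphic in $\operatorname{Re}\tau>1$ and continuous up to the boundary. As $\hat\varphi$ vanishes near $0$, the same bound gives
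$$|A_\pm(\tau)|\le C\e^{-c|\operatorname{Im}\tau|}\qquad\text{for }\pm\operatorname{Im}\tau\ge0,$$
with some $c>0$. But $A_+=A_-$ by analytic continuation, so this holds on the whole half-plane. A nonzero bounded holomorphic function there must satisfy
$$\int_\R\frac{\log|A_+(1+i\sigma)|}{1+\sigma^2}\dd\sigma>-\infty.$$
We conclude that $A_+=0$.

For each real $\tau\ge1$ we may apply this conclusion to $\e^{-i\tau\D}\varphi$. Let $\nu_\varphi$ be the projection of the measure $(\e^{it\D}\varphi)\,\nu$ to the $t$ axis. Then, with absolutely convergent integrals,
$$0=\int(t+\tau)^{1-p}\dd\nu_\varphi(t)=c_p\int_0^\infty\e^{-\lambda\tau}\lambda^{p-2}\int\e^{-\lambda t}\dd\nu_\varphi(t)\dd\lambda,\qquad\tau\ge1.$$
Two applications of the uniqueness of Laplace transforms give $\nu_\varphi=0$. Thus $\nu$ annihilates $\eta(t)\e^{i(t-t_0)\D}\varphi(x)$ for all $\eta\in C_c(\R)$ and all $t_0$. Using partitions of unity in $t$ with mesh tending to zero, we find that $\nu$ annihilates $\eta(t)\varphi(x)$.

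The projection of $\eta(t)\nu$ to $\R^3$ therefore has its Fourier transform supported at the origin, so it is a polynomial. It also integrates $\la x\ra^{-3}$ absolutely, which no nonzero polynomial on $\R^3$ does. Since $\eta$ is arbitrary, $\nu=0$.
\end{proof}

By Lemmas \ref{semi}--\ref{span}, $d\circ\Sigma$ is a continuous seminorm on $\mathcal C$ which vanishes on a dense subspace. This proves Proposition \ref{force}.

\section{Non-Uniqueness for $n=3$}

In this section we combine Propositions \ref{lin} and \ref{force}. Let $G_U=\square U+F(U)$ be the force belonging to $U$. Since $SU=U$ for $t\le1$, the functions $U-SU$ and $G_U-S_1G_U$ have compact support in $t>0$, and the first is smooth. Telescoping over the scales, we get
\begin{equation}\label{bg}
U=\Bi(G_U-F(U)),\qquad G_U=\Sigma(G_U-S_1G_U).
\end{equation}
By Proposition \ref{force}, for every $\varepsilon>0$ there is a multiscale wave $h$ with
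\begin{equation}\label{small}
\kappa(h)+\|\Bi(F(h)+G_U)\|_Z<\varepsilon.
\end{equation}

\begin{prop}\label{fix}
There is $\varepsilon>0$ with the following property. If $h\in Z$ satisfies \eqref{small}, then the equation
\begin{equation}\label{duh}
u=h-\Bi F(u)
\end{equation}
has solutions $u_\theta\in Z$, $-1\le\theta\le1$, which are pairwise distinct on every $[0,T]$.
\end{prop}

\begin{proof}
Write $u=U+h+z$. By \eqref{bg}, equation \eqref{duh} is equivalent to $Lz=\mathcal N(z)$, where
$$\mathcal N(z)=-\Bi\big(G_U+F(U+h+z)-F(U)-F'(U)z\big).$$
The constants below depend only on $p$ and $U$; in particular they do not depend on $\|h\|_Z$. Let $\varepsilon,\delta\le1$. By \eqref{cross} and \eqref{small},
$$\|\mathcal N(0)\|_Z\le C\varepsilon.$$
Next we have the pointwise bound
$$|F'(U+v)-F'(U)|\lesssim\rho^{-2}\big(|\rho^av|+|\rho^av|^{p-1}\big).$$
Use it with $|v|\le|h|+\delta\rho^{-a}$, and apply H\"older's inequality for $\mu_P$. For $\|z\|_Z,\|z'\|_Z\le\delta$ this gives
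$$\|\mathcal N(z)-\mathcal N(z')\|_Z\le C(\varepsilon+\delta)\|z-z'\|_Z.$$
Choose $\delta$ with $C\|R\|\delta\le\frac14$, and then $\varepsilon\le\delta$ with $C\|R\|\varepsilon\le\frac\delta4$. Normalize $\Phi$ so that $\|\Phi\|_Z=\frac\delta4$. For $|\theta|\le1$, the map
$$z\mapsto\theta\Phi+R\mathcal N(z)$$
is then a contraction of the closed ball of radius $\delta$ in $Z$. Since $L\Phi=0$ and $LR$ is the identity, its fixed point $z_\theta$ solves $Lz_\theta=\mathcal N(z_\theta)$.

As $\theta\Phi=z_\theta-R\mathcal N(z_\theta)$, different values of $\theta$ give different solutions. If two of them agreed on $[0,T]$, they would agree for all time by \eqref{volt}, since they are bounded for $t\ge T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
Take a multiscale wave $h$ satisfying \eqref{small} with the $\varepsilon$ of Proposition \ref{fix}. Let $(f,g)=h[0]$ and $u=u_\theta$. Then \eqref{data} and (I) hold. If the datum is supported in $|x|\le R_0$, then $u$ is supported in $|x|\le R_0+t$, by \eqref{volt} in backward cones.

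For (II) it is enough to consider $s$ close to $s_c$. The datum of $S^kh_k$ has $\Hs^s$ norm $O(2^{k(s-s_c)})$, so $h[\cdot]\in C([0,\infty);\Hs^s)$. By the linear energy estimate, it remains to show that
\begin{equation}\label{source}
\|F(u(t))\|_{H^{s-1}}\le C_T\,t^{s_c-s-1},\qquad 0<t\le T,
\end{equation}
since the right side is integrable. If $s_c\le1$, this follows from $|F(u)|\lesssim\rho^{-a-2}$ and the embedding $L^r\subset H^{s-1}$ with $\frac3r=\frac52-s$.

If $s_c>1$, the same pointwise bound gives $\|F(u(t))\|_{L^2}\lesssim t^{s_c-2}$, so $u[\cdot]\in C([0,\infty);\Hs^1)$. The local energy inequality and \eqref{data} give
$$\|\nabla u(t)\|_{L^2(|x|\le M-t)}\lesssim M^{s_c-1},\qquad M\ge t.$$
Summing over dyadic $M$, we get
$$\|\nabla F(u(t))\|_{L^2}\lesssim\|\rho^{-2}\nabla u(t)\|_{L^2}\lesssim t^{s_c-3}.$$
As $s_c<\frac32$, interpolation between $L^2$ and $H^1$ proves \eqref{source}. In particular, \eqref{duh} shows that $u$ solves \eqref{nlw} with the datum $(f,g)$.

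For (III), fix $t_0>0$ and let $v=u(t_0+\cdot)$. Then $v=w-\Bi F(v)$, where $w$ is the free wave with datum $u[t_0]$. On $[0,T]\times\R^3$, the function $v$, and hence $w$, is continuous with compact support. So the mollifications $w_\delta$ of $w$ in $x$ converge to $w$ uniformly. By \eqref{volt} and Gronwall's inequality, for small $\delta$ the equation $v_\delta=w_\delta-\Bi F(v_\delta)$ has a bounded solution on $[0,T]$, and $v_\delta\to v$ uniformly. Its datum is in $C_c^\infty$ and $F\in C^3$, so differentiating the integral equation shows that $v_\delta$ is classical. Let $\delta\to0$ and then $t_0\to0$, and use (II).
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
Now $p>5$, so $s_c>1$ and $a(p+1)<3$. We already know that $u[\cdot]\in C([0,\infty);\Hs^1)$. By $|u|\lesssim|x|^{-a}$ and dominated convergence, also $u\in C([0,\infty);L^{p+1})$.

For $0<t_1<t_2$, the linear energy changes between $t_1$ and $t_2$ by $-\iint F(u)\partial_tu$. Since $u$ is bounded for these times, the potential energy changes by $\iint F(u)\partial_tu$. Thus $E(u[t])$ is constant for $t>0$, and by continuity for $t\ge0$.

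In the approximation above, the $v_\delta$ converge uniformly and have uniformly bounded supports. Hence $F(v_\delta)\to F(v)$ in $L^1_tL^2_x$, and the convergence holds in $C([0,T];\E)$. Finally, the solutions $\lambda^au_\theta(\lambda t,\lambda x)$ have energy $\lambda^{2a-1}E(f,g)$, and their datum is supported in $|x|\le R_0/\lambda$. Since $2a<1$, this datum tends to zero in $\E$ as $\lambda\to\infty$.
\end{proof}

\section{Dense Data and Higher Dimensions}

It remains to prove Theorem \ref{dense}. Let $p>5$, and keep $h$, $(f,g)$ and $u_\theta$ as above, with $R_0\ge4$.

First let $n=3$. Given $(f_1,g_1)\in C_c^\infty\times C_c^\infty$, the data
$$(f_1,g_1)+\big(\lambda^af(\lambda\,\cdot),\lambda^{a+1}g(\lambda\,\cdot)\big)$$
tend to $(f_1,g_1)$ in $\E$ as $\lambda\to\infty$. After rescaling, it suffices to prove non-uniqueness for large $\lambda$ for the datum
$$(f,g)+\Psi_\lambda,\qquad \Psi_\lambda=\big(\lambda^{-a}f_1(\cdot/\lambda),\lambda^{-a-1}g_1(\cdot/\lambda)\big).$$
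Let $w_\lambda$ be the free wave with datum $\chi(|x|/R_0)\Psi_\lambda$. This datum has fixed support and tends to zero in $C^\infty$, so $\|w_\lambda\|_Z\to0$. For large $\lambda$, the multiscale wave $h+w_\lambda$ therefore still satisfies \eqref{small}. Section 5 gives solutions $v_\theta$ with datum $(f,g)+w_\lambda[0]$. They all agree in $|x|>t$, by \eqref{volt}, and so they differ in $\{|x|\le t\le1\}$.

For large $\lambda$ there is also a classical solution $v$ on $[0,1]$ with datum $\Psi_\lambda$. By finite speed of propagation, $v_\theta=v$ for $R_0+t\le|x|\le2R_0-t$. Use $v_\theta$ inside this annulus and $v$ outside it. We obtain distinct solutions in $C([0,1];\E)$ with datum $(f,g)+\Psi_\lambda$, and they conserve the energy as before. Continuing them from $t=1$ by Theorem \ref{cls}(I) proves the first assertion.

Now let $n\ge4$, and write points of $\R^n$ as $(x,x')\in\R^3\times\R^{n-3}$. We take the datum $\chi(|x'|)(f,g)(x)$. Fix $\theta$, and let $u^j$ be the classical solutions of Theorem \ref{energy} converging to $u_\theta$ on $[0,1]$. Choose $M_j\ge\sup|u^j|$ with $M_j\to\infty$, and put
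$$F_j(u)=\min(|u|,M_j)^{p-1}u.$$
Since $F_j$ is Lipschitz, the equation $\square v^j+F_j(v^j)=0$ on $\R^n$ has a unique global, energy conserving solution with datum $\chi(|x'|)u^j[0]$. By finite speed of propagation, $v^j(t,x,x')=u^j(t,x)$ for $t\le1$ and $|x'|\le1$.

We pass to the limit as in \cite{Sa}. We have
$$|F_j(u)|^{\frac{p+1}p}\le uF_j(u)\le(p+1)\int_0^uF_j\le|u|^{p+1}.$$
So $v^j[\cdot]$ is locally bounded in time with values in $\Hs^1$, and $F_j(v^j)$ is bounded in $L^\infty_tL^{(p+1)/p}_x$. The supports are uniformly bounded on bounded time intervals. A subsequence therefore converges in $C([0,T];L^2)$ for every $T$, and almost everywhere, to a distributional solution of \eqref{nlw}. The data converge in $\E$, so Fatou's lemma and weak lower semicontinuity give the energy inequality. The limit is a finite energy solution which equals $u_\theta(t,x)$ for $t\le1$ and $|x'|\le1$. Different values of $\theta$ thus give different solutions, and Theorem \ref{dense} is proved. \qed

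\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, Non-uniqueness of Leray solutions of the forced Navier--Stokes equations, Ann. of Math. 196 (2022).

\bibitem{CCT} M. Christ, J. Colliander and T. Tao, Ill-posedness for nonlinear Schr\"odinger and wave equations, arXiv:math/0311048.

\bibitem{CP} M. P. Coiculescu and S. Palasek, Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data, preprint (2025).

\bibitem{FW} D. Fang and C. Wang, Some remarks on Strichartz estimates for homogeneous wave equation, Nonlinear Anal. 65 (2006).

\bibitem{GV} J. Ginibre and G. Velo, The global Cauchy problem for the non linear Klein--Gordon equation, Math. Z. 189 (1985).

\bibitem{GLNY} Z. Guo, J. Li, K. Nakanishi and L. Yan, On the boundary Strichartz estimates for wave and Schr\"odinger equations, J. Differential Equations 265 (2018).

\bibitem{IMM} S. Ibrahim, M. Majdoub and N. Masmoudi, Well- and ill-posedness issues for energy supercritical waves, Anal. PDE 4 (2011).

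\bibitem{JS} H. Jia and V. \v Sver\'ak, Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?, J. Funct. Anal. 268 (2015).

\bibitem{Jo} F. John, Blow-up of solutions of nonlinear wave equations in three space dimensions, Manuscripta Math. 28 (1979).

\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, Diffractive nonlinear geometric optics with rectification, Indiana Univ. Math. J. 47 (1998).

\bibitem{Le} G. Lebeau, Perte de r\'egularit\'e pour les \'equations d'ondes sur-critiques, Bull. Soc. Math. France 133 (2005).

\bibitem{LS} H. Lindblad and C. D. Sogge, On existence and scattering with minimal regularity for semilinear wave equations, J. Funct. Anal. 130 (1995).

\bibitem{Li} J.-L. Lions, Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires, Dunod, Paris, 1969.

\bibitem{QZ} P. Qu and M. Zhang, Sharp non-uniqueness of weak solutions to the semilinear wave equation, arXiv:2609.15442.

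\bibitem{Se} I. E. Segal, The global Cauchy problem for a relativistic scalar field with power interaction, Bull. Soc. Math. France 91 (1963).

\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, On blow-up for the supercritical defocusing nonlinear scalar wave equation, arXiv:2610.19757.

\bibitem{SS} J. Shatah and M. Struwe, Well-posedness in the energy space for semilinear wave equations with critical growth, Internat. Math. Res. Notices (1994).

\bibitem{Sa} W. A. Strauss, On weak solutions of semi-linear hyperbolic equations, An. Acad. Brasil. Ci. 42 (1970).

\bibitem{St} M. Struwe, On uniqueness and stability for supercritical nonlinear wave and Schr\"odinger equations, Int. Math. Res. Not. (2006).

\bibitem{Vi} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, preprints (2018).

\end{thebibliography}

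\end{document}
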